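\documentclass[11pt,reqno]{amsart}
\usepackage{mathtools,amssymb,amsthm,microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dd}{\,\mathrm d}

\title[Obstructed Hopf maps]{Obstructed Hopf maps and nonunique tangent maps into surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We construct a smooth metric on the two-sphere and a stationary harmonic
map from the four-ball into it that has an isolated singularity with a
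continuum of tangent maps. This answers a question of White from 1992,
for harmonic maps with isolated singularities, in the lowest possible
domain dimension. The links are branched Hopf maps, which carry an extra
Jacobi field for every target metric. We show that its leading
obstruction can be prescribed as a function of the branch value, while
the next obstruction is made negative.
\end{abstract}

\maketitle

\section{Introduction}

Let \(N\) be a closed smooth Riemannian manifold, and let
\(u:B^n\to N\) be a harmonic map of finite energy that is smooth away
from the origin. A \emph{tangent map} of \(u\) at the origin is a limit of
the rescalings \(u(r_i\,\cdot)\) along a sequence \(r_i\to0\). It is
homogeneous of degree zero, and its restriction to \(S^{n-1}\) is its
\emph{link}.

Simon proved that a tangent map with smooth link is unique when \(N\) is
real analytic \cite{Simon}. Gulliver and White proved uniqueness for every
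smooth \(N\) when \(n=3\) and \(\dim N=2\) \cite{GW}. White then found
smooth targets of dimensions four and five for which uniqueness fails.
The first of his open questions is whether tangent maps must be unique
when the target is two-dimensional \cite[Open question~1]{White}. We show
that they need not be.

\subsection{Obstructions along branched Hopf maps}

Identify \(S^2\) with \(\C\cup\{\infty\}\), with coordinate \(w\). On
\(S^3\subset\C^2\) set
\begin{equation}\label{eq:h}
 h=\frac{z_2^2+z_1^2}{z_2^2-z_1^2},\qquad h_b=e^{2b}h\quad(b\in\C),
 \qquad v=\frac{2}{z_2^2-z_1^2}\,\partial_w .
\end{equation}
Each \(h_b\) is the Hopf map followed by a rational map of degree two
with branch values \(\pm e^{2b}\). It is harmonic for every conformal
metric on the target, and \(v\) is a Jacobi field along \(h\) for every
such metric.

Call a metric \emph{admissible} if it is smooth, conformal, and invariant
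under \(w\mapsto-w\). In Section~\ref{sec:energy} a finite symmetry group
cuts the Jacobi kernel down to the direction of the modulus \(b\) and the
direction \(\xi v\), \(\xi\in\C\). The Lyapunov--Schmidt reduction of the
link energy then takes the form
\begin{equation}\label{eq:E}
 E(b,\xi)=c_4(b)|\xi|^4+c_6(b)|\xi|^6+O(|\xi|^8).
\end{equation}

\begin{theorem}\label{thm:prescribe}
Let \(\gamma:\C\to\R\) be smooth with \(\gamma(0)=0\). For every
sufficiently small \(\delta>0\) there is an admissible metric such that
\[
 c_4(b)=\gamma(b/\delta)\quad\text{for }|b|\le\delta,
 \qquad\text{and}\qquad c_6(0)<0 .
\]
\end{theorem}

\subsection{Nonunique tangent maps}

A suitable choice of \(\gamma\) gives the main result.

\begin{theorem}\label{thm:main}
There are a \(C^\infty\) metric \(g\) on \(S^2\), a stationary harmonic map
\(u:B^4\to(S^2,g)\), and a nondegenerate segment \(I\subset\C\) with the
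following properties. The map \(u\) is smooth away from the origin, and
\(|du(X)|\le C/|X|\). The links of its tangent maps at the origin are
exactly the maps \(h_b\) with \(b\in I\).
\end{theorem}

These links have different branch values, so they are not rotations of one
another. The domain dimension is optimal by \cite{GW}, and the metric cannot
be analytic by \cite{Simon}. Products with \(\R^{n-4}\) give stationary
examples in every dimension \(n\ge4\). Our map belongs to the class
considered in \cite[Theorem~2]{White}. We do not claim that it minimizes
energy, and we do not settle the question for minimizers.

We follow the scheme of Chen and Lien \cite{ChenLien}, who constructed
special Lagrangian singularities with logarithmic convergence. They isolate
an excess Jacobi mode by symmetry, compute its corrected obstruction, and
balance the obstruction against the radial derivative. Slow solutions driven
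by obstructions go back to Adams and Simon \cite{AdamsSimon}. In our setting,
with \(\tau=-\log r\) and \(p=|\xi|^2\), the leading balance is
\begin{equation}\label{eq:balance}
 b'=-p^2\nabla c_4,\qquad p'=-p^2(2c_4+3c_6p),
\end{equation}
up to positive factors. Where \(c_4>0\), the amplitude \(|\xi|\) decays like
\(|\log r|^{-1/2}\) and \(b\) converges. When \(c_4\) is small and
\(c_6<0\), the two obstructions can nearly cancel. The amplitude then
persists long enough to move \(b\) through an infinite distance.

Trapping a trajectory in a winding valley of a flat function is White's idea
\cite{White}. Hirsch extended that construction to minimizing
\(p\)-harmonic maps \cite{Hirsch}. White's flat function is a warping factor
on a two-dimensional factor of the target, and a surface has no room for
such a factor. Here the flat function is the obstruction \(c_4\). It depends
on the metric near the branch values through a nonlocal elliptic operator,
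which we invert. Branch points also produce nonintegrable Jacobi fields
along harmonic two-spheres in \(S^3\) and \(S^4\) \cite{LemaireWood}.

\section*{AI Usage Statement}
The arguments and the text of this paper were produced by an AI system.
They have not been independently refereed.

\section{The Energy Near a Branched Hopf Map}\label{sec:energy}

\subsection{A splitting of the energy}

Let \(\dd\mu=(4\pi)^{-1}\dd\mathrm{vol}_{S^3}\) and
\(F_g(u)=\int|du|_g^2\dd\mu\). Let \(R\) generate the circle action
\(X\mapsto e^{i\alpha}X\), whose orbits are the Hopf fibres. Set
\(Z=\bar z_2\partial_{z_1}-\bar z_1\partial_{z_2}\). In a holomorphic
coordinate on the target with \(g=\varrho|dw|^2\),
\[
 |du|_g^2=\varrho(u)\bigl(|Ru|^2+2|Zu|^2+2|\bar Zu|^2\bigr).
\]
Note that \(Rh=\bar Zh=0\). The next identity is a CR version of
Lichnerowicz's splitting of the energy on a K\"ahler manifold
\cite{Lichnerowicz}.

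\begin{lemma}\label{lem:split}
Let \(u_\lambda\) be a homotopy from \(u_0=h\) to \(u_1=u\), and let \(\omega\)
be the area form of \(g\). Then \(F_g(u)-F_g(h)\) equals
\begin{equation}\label{eq:split}
 \int\Bigl(4\varrho(u)|\bar Zu|^2+\varrho(u)|Ru|^2
 +4\int_0^1\omega(\partial_\lambda u_\lambda,Ru_\lambda)\dd\lambda\Bigr)\dd\mu .
\end{equation}
\end{lemma}

\begin{proof}
Let \(\vartheta\) be the standard contact form, so that
\(\vartheta\wedge d\vartheta=2\dd\mathrm{vol}\). Then
\(\varrho(|Zu|^2-|\bar Zu|^2)\dd\mathrm{vol}=\vartheta\wedge u^*\omega\).
Put \(a=\omega(\partial_\lambda u_\lambda,du_\lambda)\). By Cartan's formula
and Stokes' theorem,
\[
 \frac{d}{d\lambda}\int\vartheta\wedge u_\lambda^*\omega
 =\int\vartheta\wedge da=\int d\vartheta\wedge a=2\int a(R)\dd\mathrm{vol}.
\]
Integrate in \(\lambda\), and substitute in the formula for \(|du|_g^2\).
\end{proof}

Thus all the maps \(h_b\) are harmonic and have the same energy. Both sides
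of the identity are linear in \(\varrho\).

We will expand \eqref{eq:split} at maps written in a holomorphic coordinate
as \(u=h+\xi v+\eta\), with \(\xi\) real. Since \(\bar Zv=0\) and
\(Rv=-2iv\), the map \(h+\xi v\) sends each fibre twice around a circle of
radius \(\rho=|\xi v|\). Average the integrand over a fibre, and sort the
result by its degree in \(\eta\).

The part of degree zero is \(4\rho^2\) times the mean of \(\varrho\) on that
circle minus its mean on the enclosed disc. It equals
\begin{equation}\label{eq:deg0}
 \tfrac12\rho^4\Delta\varrho(h)+\tfrac1{24}\rho^6\Delta^2\varrho(h)+O(\rho^8).
\end{equation}
The first variation of the last two terms of \eqref{eq:split} in the
direction \(\eta\) is the fibre average of
\(-2\re\bar\eta\,[\varrho\,(R^2u+2iRu)+\varrho_w(Ru)^2]\). The part of
degree one is therefore the fibre average of
\begin{equation}\label{eq:deg1}
 8\xi^2\re\bigl(\bar\eta\,v^2\varrho_w(h+\xi v)\bigr).
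\end{equation}
Every remaining Taylor monomial is a \(j\)-th derivative of \(\varrho\) at
\(h\) times \(j+2\) factors. These factors are taken from
\(\xi v,\eta,R\eta,\bar Z\eta\) and their conjugates, and at least two of them
involve \(\eta\). The monomials with \(j=0\) give
\begin{equation}\label{eq:deg2}
 \varrho(h)\bigl(4|\bar Z\eta|^2+|R\eta|^2+2\im(\bar\eta R\eta)\bigr).
\end{equation}

\subsection{The symmetry class and its Jacobi fields}

From now on \(g\) is admissible. All maps, and all sections of
\(h^*TS^2\), are assumed equivariant in the sense that
\begin{equation}\label{eq:sym}
 u(-z_1,z_2)=u(z_1,z_2),\qquad u(z_2,z_1)=-u(z_1,z_2).
\end{equation}
These symmetries act by isometries, so the harmonic map operator preserves
the class. A section \(V\) has \emph{frequency} \(m\) if \(RV=imV\). Only even
frequencies occur, because \eqref{eq:sym} implies \(u(-X)=u(X)\).

By \eqref{eq:deg2}, half the Hessian of \(F_g\) at \(h\) is a Hermitian form
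\(Q_g\) for which different frequencies are orthogonal. In frequency \(m\),
\begin{equation}\label{eq:Q}
 Q_g(V)=\int\bigl(4|\bar ZV|_g^2+m(m+2)|V|_g^2\bigr)\dd\mu .
\end{equation}

\begin{lemma}\label{lem:kernel}
For every admissible \(g\), the form \(Q_g\) is nonnegative, with kernel
\(K=\C\,h\partial_w\oplus\C v\).
\end{lemma}

\begin{proof}
For even \(m\) we have \(m(m+2)\ge0\), with equality only for \(m=0,-2\). A
section of frequency \(m\) with \(\bar ZV=0\) has the form
\(P(z_2^2-z_1^2)^{-2}\partial_w\), where \(P\) is a homogeneous polynomial of
degree \(4+m\). By \eqref{eq:sym}, \(P\) is even in \(z_1\) and antisymmetric.
This leaves \(z_2^4-z_1^4\) for \(m=0\), and \(z_2^2-z_1^2\) for \(m=-2\).
\end{proof}

\subsection{The reduced energy}

Fix an admissible metric \(g_0\) that equals \(|dw|^2/(4|w|^2)\) on
\(\{\frac12<|w|<2\}\). Put \(\Psi(V)=\exp^{g_0}_hV\). Let \(K^\perp\) be the
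\(L^2(g_0)\)-orthogonal complement of \(K\) in the space of \(H^4\) sections.
Then
\begin{equation}\label{eq:chart}
 (b,\xi,W)\longmapsto e^{2b}\Psi(\xi v+W),\qquad W\in K^\perp,
\end{equation}
is a smooth chart on equivariant \(H^4\) maps near \(h\). Let \(g_b\) be the
pullback of \(g\) by \(w\mapsto e^{2b}w\). The energy of \eqref{eq:chart} is
\(F_{g_b}(\Psi(\xi v+W))\).

By Lemma~\ref{lem:kernel} and the implicit function theorem, for small
\((b,\xi)\) this energy has a unique small critical point \(W=W_0(b,\xi)\).
It is a local minimum in \(W\), it depends smoothly on \((b,\xi)\), and
\(W_0=O(|\xi|^2)\). Define
\[
 E(b,\xi)=F_{g_b}\bigl(\Psi(\xi v+W_0)\bigr)-F_g(h).
\]
The circle action rotates \(\xi\) and preserves \(E\). Since \(v\in K\), the
term of order two vanishes. This gives \eqref{eq:E}, with smooth
coefficients, and the expansion may be differentiated.

In a holomorphic coordinate,
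\[
 \Psi(\xi v+\xi^2y)=h+\xi v+\xi^2\bigl(y-\tfrac12\Gamma_0v^2\bigr)+O(\xi^3),
\]
where \(\Gamma_0\) is the Christoffel symbol of \(g_0\) at \(h\). By
\eqref{eq:deg0}--\eqref{eq:deg2}, the coefficient of \(\xi^4\) in the energy
of this map is \(Q(y)+2\re\ell(y)+d\). Here \(Q=Q_{g_b}\), and the
conjugate-linear functional \(\ell\) depends only on the component of \(y\) of
frequency \(-4\). Let \(\cH_k\) be the space of \(H^1\) sections of frequency
\(-2k\), with norm \(\|\cdot\|\). Then
\begin{equation}\label{eq:c4}
 c_4(b)=\min_{y\in\cH_2}\bigl(Q(y)+2\re\ell(y)+d\bigr).
\end{equation}
The objects \(Q\), \(\ell\) and \(d\) are linear in the metric \(g_b\).

\section{Obstructions for a Concentrated Metric}\label{sec:bump}

\subsection{Coordinates at the branch fibres}

Near \(w=\pm1\) use the coordinate \(t=\frac12\log(\pm w)\). There
\(g_0=|dt|^2\), the map \(\Psi\) is addition, and multiplication by \(e^{2b}\)
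is translation by \(b\).

Fix \(R_1>0\). Let \(\cU\) be the set of real \(\varphi\in C^1(\C)\) that are
supported in \(\{|s|\le R_1^2\}\) and satisfy \(\|\varphi\|_{C^1}<\frac12\).
For small \(\delta\), consider the metric
\begin{equation}\label{eq:metric}
 g=g_0+\varphi(t/\delta)\,|dt|^2,
\end{equation}
with the same perturbation at both points \(w=\pm1\). If \(b=\delta\beta\),
then \(g_b\) is the sum of \((g_0)_b\) and the perturbation defined by
\(\varphi_\beta=\varphi(\beta+\cdot)\). Write
\[
 \kappa=\frac1{4\pi}\log\frac1\delta .
\]
In this section, implied constants do not depend on \(\delta\).

The preimages of \(\pm1\) under \(h\) are the fibres \(z_1=0\) and \(z_2=0\),
which are exchanged by \eqref{eq:sym}. Near the first, put \(z=z_1/z_2\) and
define \(\zeta\) and \(\theta\) by
\[
 \zeta^2=t(h)=\operatorname{artanh}(z^2),\quad \zeta=z+O(z^5),\qquad
 \theta=-\arg(z_1^2+z_2^2).
\]
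Then \(v=\nu(\zeta)e^{i\theta}\partial_t\). Sections in \(\cH_k\) take the form
\(y(\zeta)e^{ik\theta}\partial_t\) with \(y\) even. Fix a small \(r_0\). On
symmetric integrands, the two tubes \(|\zeta|<r_0\) together carry the measure
\(J(\zeta)\dd A_\zeta\dd\theta/2\pi\). The functions \(\nu\) and \(J\) are
smooth, positive and even, and \(\nu(0)=J(0)=1\).

For a metric \((g_0)_b+\varphi(t/\delta)|dt|^2\) with \(\varphi\in\cU\), the
tubes contribute
\begin{equation}\label{eq:Qlocal}
 \int\bigl(1+\varphi(\zeta^2/\delta)\bigr)
 \bigl(4|\partial_{\bar\zeta}y+kAy|^2+4k(k-1)J|y|^2\bigr)\dd A_\zeta
\end{equation}
to \(Q(y)\). Here \(A\) is smooth and \(A=O(|\zeta|)\).

Put \(\zeta=\sqrt\delta\,\sigma\). The perturbation is supported in
\(|\sigma|\le R_1\). Define
\begin{equation}\label{eq:G}
 G(\beta)=\cK\varphi(\beta)=\int_\C\varphi(\beta+\sigma^2)\dd A_\sigma
 =\frac12\int_\C\frac{\varphi(s)}{|s-\beta|}\dd A_s .
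\end{equation}
We write \(\partial\) for the holomorphic derivative in \(s\) or \(\beta\).

Let \(\langle y\rangle\) be the mean of \(y\) on the circle \(|\sigma|=R_1\).
Let \(\psi_k\in\cH_k\) be the section that is supported in the tubes and has
coefficient
\[
 \psi(\zeta)=\frac1{2\pi}\log\frac{r_0}{\max(|\zeta|,R_1\sqrt\delta)} .
\]
On the support of the perturbation, \(\psi\) is a constant
\(\kappa+O(1)\).

\begin{lemma}\label{lem:log}
Let \(k\in\{2,3\}\) and \(y\in\cH_k\). Then \(Q(y)\asymp\|y\|^2\), and
\begin{gather}
 Q(\psi_k,y)=\overline{\langle y\rangle}+O(\|y\|),\qquad
 Q(\psi_k)=\kappa+O(1),\label{eq:log}\\
 |\langle y\rangle|\le C\sqrt\kappa\,\|y\|,\qquad
 \int_{|\sigma|\le R_1}|y-\langle y\rangle|^2\dd A_\sigma\le C\|y\|^2 .
 \label{eq:poincare}
\end{gather}
\end{lemma}

\begin{proof}
Both terms of \eqref{eq:Q} are nonnegative, so \(Q\) is comparable to
\(Q_{g_0}\). The latter form is elliptic and positive definite on \(\cH_k\).

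Since \(\nabla\psi=0\) on the support of the perturbation, the principal
term of \(Q(\psi_k,y)\) in \eqref{eq:Qlocal} is
\(\int\nabla\psi\cdot\nabla\bar y\dd A_\zeta\). This is
\(\overline{\langle y\rangle}\) minus the mean of \(\bar y\) on
\(|\zeta|=r_0\). The other terms are \(O(\|y\|)\), because
\(|\zeta||\nabla\psi|\) and \(\|\psi\|_{L^2}\) are bounded. For \(y=\psi_k\)
the other terms are \(O(1)\). This proves \eqref{eq:log}.

The first bound in \eqref{eq:poincare} follows from \eqref{eq:log} and the
Cauchy--Schwarz inequality. The second is the Poincar\'e inequality in
\(\sigma\), since the Dirichlet integral is scale invariant.
\end{proof}

\subsection{The quartic coefficient}

\begin{proposition}\label{prop:c4}
There is a smooth function \(\cS_\delta\) on \(\{|\beta|<3\}\times\cU\), each
of whose derivatives is bounded independently of \(\delta\), with the
following property. If \(\varphi\) is smooth and \(\varphi_\beta\in\cU\), then
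the metric \eqref{eq:metric} satisfies
\begin{equation}\label{eq:c4exp}
 c_4(\delta\beta)=\frac1{2\delta}\Delta G(\beta)-16\kappa|\partial G(\beta)|^2
 +\cS_\delta(\beta,\varphi_\beta).
\end{equation}
The minimizer in \eqref{eq:c4} satisfies
\(\|y\|\le C(1+\sqrt\kappa\,|\partial G(\beta)|)\).
\end{proposition}

\begin{proof}
Write \(\ell=\ell_0+\ell_1\) and \(d=d_0+d_1\), where the index \(0\) marks
the contribution of \((g_0)_b\). These contributions are bounded and smooth
in \(b\). The functional \(\ell_0\) vanishes on sections supported in the
tubes, where \((g_0)_b=|dt|^2\). By \eqref{eq:deg0} and \eqref{eq:deg1},
\[
 d_1=\frac1{2\delta}\int\nu^4J\,(\Delta\varphi_\beta)(\sigma^2)\dd A_\sigma,
 \qquad
 \ell_1(y)=4\int\bar y\,\nu^2J\,(\partial\varphi_\beta)(\sigma^2)\dd A_\sigma .
\]

The function \(\nu^4J-1\) is smooth and even in \(\zeta\), and it vanishes at
\(0\). In the variable \(s=\sigma^2\), the kernel \((\nu^4J-1)/(\delta|s|)\) is
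therefore \(O(1)\), with gradient \(O(|s|^{-1})\). One integration by parts
shows that \(d_1-\Delta G(\beta)/(2\delta)\) is a linear functional of
\(\varphi_\beta\), bounded in the \(C^1\) norm uniformly in \(\delta\).

Put \(q=4\partial G(\beta)\), which is also a bounded linear functional of
\(\varphi_\beta\in C^1\). Since \(\nu^2J=1+O(\delta)\) on the support,
\eqref{eq:poincare} gives
\[
 \ell(y)=q\overline{\langle y\rangle}+O(\|y\|),\qquad
 \ell(\psi_2)=q\kappa+O(1).
\]
Substitute \(y=-q\psi_2+y'\). By \eqref{eq:log},
\[
 Q(y)+2\re\ell(y)=-\kappa|q|^2+e+Q(y')+2\re\ell'(y'),
\]
where \(e=O(1)\), and \(\ell'=\ell-qQ(\psi_2,\cdot)\) has norm \(O(1)\). The
minimum over \(y'\) is attained at a bounded \(y'\). Its value is
\(-\langle\ell',Q^{-1}\ell'\rangle\).

The quantities \(e\), \(\ell'\) and \(Q\) are polynomials in
\(\varphi_\beta\in C^1\). The estimates above bound their coefficients
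uniformly in \(\delta\), and they depend on \(b\) smoothly and only through
\((g_0)_b\). As \(Q\) is uniformly coercive, the proposition follows.
\end{proof}

\subsection{The sextic coefficient}

A source concentrated at a branch fibre has logarithmically large
self-energy. This gives a negative term in \(c_6\).

\begin{proposition}\label{prop:c6}
Let \(\varphi\in\cU\) be smooth. Suppose that \(\|\varphi\|_{C^4}\le C_0\),
\(|\partial G(0)|\le\kappa^{-1/2}\), and \(c_4(0)=0\). Then
\begin{equation}\label{eq:c6}
 \delta^2c_6(0)\le\frac{\Delta^2G(0)}{24\,\delta}
 -16\kappa|\partial^2G(0)|^2+C\sqrt\kappa ,
\end{equation}
where \(C\) depends only on \(C_0\), \(R_1\) and \(g_0\).
\end{proposition}

\begin{proof}
Let \(y\) be the minimizer in \eqref{eq:c4} at \(b=0\). It is smooth, and
\(\|y\|\le C\) by Proposition~\ref{prop:c4}. For smooth \(y_3\in\cH_3\),
consider
\[
 u_\xi=\Psi(\xi v+\xi^2y+\xi^3y_3).
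\]
By the circle symmetry, its energy depends only on \(|\xi|\). Since
\(c_4(0)=0\), this energy is \(F_g(h)+e_6\xi^6+O(\xi^8)\) for real \(\xi\). Both
\(y\) and \(y_3\) lie in \(K^\perp\), so minimality of \(W_0\) gives
\(c_6(0)\le e_6\). The coefficient \(e_6\) is continuous in \(y_3\in\cH_3\).
We may therefore take
\[
 y_3=-\delta^{-1}q_3\psi_3,\qquad q_3=4\partial^2G(0).
\]
Terms that are cubic in \(y\) have nonzero frequency, so they integrate to
zero. We estimate the other terms.

The metric \(g_0\) contributes \(Q_{g_0}(y_3)\) and multilinear terms with
bounded coefficients. The latter are at most
\(C(1+\|y\|)^2+C(1+\|y\|)\|y_3\|\). By \eqref{eq:log}, the total is
\[
 \delta^{-2}\bigl(\kappa|q_3|^2+O(1)\bigr).
\]

For the perturbation, each derivative of the metric costs a factor
\(\delta^{-1}\), and \(\dd A_\zeta=\delta\dd A_\sigma\). By \eqref{eq:deg0}, the
term containing only \(v\) is
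\[
 \frac1{24\delta^3}\int\nu^6J\,(\Delta^2\varphi)(\sigma^2)\dd A_\sigma
 =\frac{\Delta^2G(0)}{24\delta^3}+O(\delta^{-2}).
\]
By \eqref{eq:deg1}, the term linear in \(y_3\) is
\[
 \frac8\delta\re\int\bar y_3\,\nu^3J\,(\partial^2\varphi)(\sigma^2)\dd A_\sigma
 =\delta^{-2}\bigl(-2\kappa|q_3|^2+O(1)\bigr).
\]
The term linear in \(y\) contains three derivatives of \(\varphi\). It is
\(O(\delta^{-2}\sqrt\kappa)\) by \eqref{eq:poincare}.

It remains to treat the monomials with factors \((y,y,v,v)\), \((y,y_3,v)\)
and \((y_3,y_3)\). They contain two, one and zero derivatives of \(\varphi\),
respectively. On the support of the perturbation, in \(L^2(\dd A_\zeta)\), the
sections \(y\) and \(\bar Zy\) are \(O(1)\). The sections \(y_3\) and
\(\bar Zy_3\) are \(O(\kappa\delta^{-1/2})\) there, because \(\psi\) is constant
on that set. The three contributions are thus \(O(\delta^{-2})\),
\(O(\kappa\delta^{-3/2})\) and \(O(\kappa^2\delta^{-1})\). Adding all the terms
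gives \eqref{eq:c6}.
\end{proof}

\section{Inversion and Solvability}\label{sec:inversion}

\subsection{A local right inverse}

The operator \(\cK\) in \eqref{eq:G} has Fourier multiplier \(\pi/|k|\). It is
a multiple of the Riesz potential of order one. In particular, for
\(0<\alpha<1\) it maps compactly supported \(C^{j,\alpha}\) functions boundedly
into \(C^{j+1,\alpha}_{\mathrm{loc}}\) \cite[Chapter~V]{Stein}.

Write \(D_r\) for the disc of radius \(r\) about \(0\). Fix a smooth radial
cutoff \(\chi\) that equals \(1\) on \(D_1\) and has compact support in \(D_2\).
Let \(\mathcal B\) be the space of real \(C^{4,\alpha}\) functions supported in
\(\overline{D_4}\). For \(f\in\mathcal B\) and large \(L\), set
\[
 \varphi_f=-\frac2{\pi^2}\,\chi(\cdot/L)\,\cK f,\qquad G_f=\cK\varphi_f .
\]
Without the cutoff, the second derivatives of \(G_f\) would be those of
\(\pi^{-1}\log|\cdot|*f\). On \(D_5\), the cutoff changes them by integrals
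over \(|s|\ge L\) of a kernel of size \(|s|^{-3}\) against
\(\cK f=O(\|f\|_{C^0}|s|^{-1})\). Hence
\begin{align}
 \tfrac12\Delta G_f&=f+S_Lf\quad\text{on }D_5,\label{eq:SL}\\
 \partial^2G_f(0)&=-\frac1{2\pi}\,\mathrm{p.v.}\!\int\frac{f(s)}{s^2}\dd A_s
 +O(L^{-2}\|f\|_{C^0}).\label{eq:hess}
\end{align}
For each \(j\), the linear operator \(S_L\) has norm \(O(L^{-2})\) from \(C^0\)
to \(C^j(D_5)\).

Choose a smooth, real, even function \(f_0\) with compact support in
\(\{2<|s|<3\}\) and \(\int f_0s^{-2}\dd A_s\ne0\). For large \(L\), the operator
\(\chi S_L\) has norm at most \(\frac14\) on \(\mathcal B\). The equation
\(f_1=f_0-\chi S_Lf_1\) then has a unique solution, which is even and equals
\(f_0+O(L^{-2})\). By \eqref{eq:hess}, we can fix \(L\) so that
\begin{equation}\label{eq:f1}
 \partial G_{f_1}(0)=0,\qquad \partial^2G_{f_1}(0)\ne0 .
\end{equation}
Put \(R_1^2=2L+4\). Multiply \(f_0\) by a small constant, so that
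\(\|\varphi_f\|_{C^1}<\frac14\) whenever \(\|f\|_{\mathcal B}\le3\|f_0\|_{\mathcal B}\).

\subsection{Prescribing the obstruction}

\begin{proof}[Proof of Theorem~\ref{thm:prescribe}]
Define
\[
 \cR(f)(\beta)=-16\kappa|\partial G_f(\beta)|^2
 +\cS_\delta\bigl(\beta,\varphi_f(\beta+\cdot)\bigr).
\]
Since \(\varphi_f\in C^{5,\alpha}\), the map \(\beta\mapsto\varphi_f(\beta+\cdot)\)
is of class \(C^{4,\alpha}\) with values in \(C^1\). By
Proposition~\ref{prop:c4}, \(\cR\) is a smooth map from the ball of radius
\(3\|f_0\|_{\mathcal B}\) into \(C^{4,\alpha}(\overline{D_2})\). It is
\(O(\kappa)\), and so is its derivative. For small \(\delta\), the right side of
\begin{equation}\label{eq:fixed}
 f=f_0-\chi\,\bigl(S_Lf+\delta\cR(f)-\delta\gamma\bigr)
\end{equation}
is therefore a contraction of the closed ball of radius
\(2\|f_0\|_{\mathcal B}\). Its fixed point satisfies
\(f=f_1+O(\delta\kappa)\) in \(\mathcal B\).

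To see that \(f\) is smooth, we use the translation argument of
\cite{Angenent}. The function \(f\) is supported in \(D_3\). For small
\(a\in\C\), its translate \(f(\cdot+a)\) solves the equation obtained from
\eqref{eq:fixed} by translating \(f_0\), \(\gamma\), both cutoffs, and the first
argument of \(\cS_\delta\). These data are smooth, so the translated
contractions depend smoothly on \(a\). By the implicit function theorem,
\(a\mapsto f(\cdot+a)\) is smooth with values in \(\mathcal B\). Hence \(f\) is
smooth, and \(\varphi=\varphi_f\) defines an admissible metric
\eqref{eq:metric}.

Write \(G=G_f\). On \(D_1\) we have \(\chi=1\) and \(f_0=0\). There
\eqref{eq:SL} and \eqref{eq:fixed} give
\begin{equation}\label{eq:design}
 \tfrac12\Delta G=\delta\bigl(\gamma+16\kappa|\partial G|^2
 -\cS_\delta(\beta,\varphi_\beta)\bigr).
\end{equation}
By \eqref{eq:c4exp}, this says that \(c_4(\delta\beta)=\gamma(\beta)\) on
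\(\overline{D_1}\).

It remains to find the sign of \(c_6(0)\). The function \(\varphi\) is bounded in
\(C^{5,\alpha}\) independently of \(\delta\). So \eqref{eq:design} gives
\(\Delta G=O(\delta\kappa)\) in \(C^1(D_1)\), and consequently
\[
 \Delta|\partial G|^2
 =4|\partial^2G|^2+\tfrac14|\Delta G|^2
 +2\re\bigl(\overline{\partial G}\,\partial\Delta G\bigr)
 =4|\partial^2G|^2+O(\delta\kappa).
\]
Applying \(\Delta\) to \eqref{eq:design} now yields
\[
 \Delta^2G(0)=128\,\delta\kappa\,|\partial^2G(0)|^2+O(\delta).
\]
By \eqref{eq:f1}, we have \(\partial G(0)=O(\delta\kappa)\), and
\(\partial^2G(0)\) has a nonzero limit as \(\delta\to0\). Also
\(c_4(0)=\gamma(0)=0\). Proposition~\ref{prop:c6} applies and gives
\[
 \delta^2c_6(0)\le\Bigl(\frac{16}3-16\Bigr)\kappa|\partial^2G(0)|^2+C\sqrt\kappa .
\]
The right side is negative for small \(\delta\).
\end{proof}

\section{The Reduced Radial Equation}\label{sec:reduced}

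In this section \(g\) is a fixed admissible metric, and constants may depend
on it. With \(\tau=-\log r\), a map on the punctured ball is harmonic exactly
when
\begin{equation}\label{eq:cyl}
 \nabla_\tau u_\tau-2u_\tau=\tfrac12\nabla F_g(u).
\end{equation}
Here \(\nabla F_g\) is the \(L^2\) gradient on the link.

We use the following form of the centre manifold theorem \cite{VI}. Let
\(\cZ=\cZ_0\oplus\cZ_-\oplus\cZ_+\) be a Hilbert space with
\(\dim\cZ_0<\infty\). Let \(\mathcal L\) vanish on \(\cZ_0\). Suppose that
\(\mathcal L\) on \(\cZ_-\), and \(-\mathcal L\) on \(\cZ_+\), generate
exponentially decaying strongly continuous semigroups. Let
\(\mathcal N:\cZ\to\cZ\) be smooth near \(0\), with \(\mathcal N(0)=0\) and
\(D\mathcal N(0)=0\). Then there is a \(C^3\) submanifold through \(0\), tangent
to \(\cZ_0\), carrying a \(C^2\) vector field whose trajectories solve
\(\mathbf z'=\mathcal L\mathbf z+\mathcal N(\mathbf z)\).

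\begin{proposition}\label{prop:reduced}
Near \(0\in\C^2\) there are a \(C^2\) vector field \(Y(b,\xi)\) and a \(C^3\)
family \(U(b,\xi)\) of \(H^4\) maps \(S^3\to S^2\), with \(U(b,0)=h_b\), such
that \(U\) sends trajectories of \(Y\) to solutions of \eqref{eq:cyl}. Moreover
\begin{equation}\label{eq:Y}
 Y=-\bigl(a_1(b)\nabla_bE,\ a_2(b)\nabla_\xi E\bigr)+O(|\xi|\,|dE|),
\end{equation}
where \(a_1\) and \(a_2\) are positive and continuous.
\end{proposition}

\begin{proof}
For \(u=\Psi(V)\), equation \eqref{eq:cyl} reads
\[
 V_{\tau\tau}-2V_\tau=\mathcal JV+N(V,\nabla V,V_\tau).
\]
Here \(\mathcal J\) is the self-adjoint operator associated with \(Q_g\), and
\(N\) is smooth and vanishes to second order. Take \((V,V_\tau)\) in
\(\cZ=H^4\times H^3\), normed by powers of \(1+\mathcal J\). An eigenvalue
\(\lambda\ge0\) of \(\mathcal J\) gives the exponents \(1\pm\sqrt{1+\lambda}\).
The hypotheses above thus hold with \(\cZ_0=K\times\{0\}\).

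Parametrize the centre manifold by the coordinates \((b,\xi)\) of
\eqref{eq:chart}, and write its first component as
\[
 U=e^{2b}\Psi(\xi v+W_0+P).
\]
The functions \(Y\) and \(P\) vanish at the origin together with their first
derivatives. Since \(u_\tau=dU(Y)\), equation \eqref{eq:cyl} becomes
\begin{equation}\label{eq:onM}
 \tfrac12\nabla F_g(U)=-2\,dU(Y)+O\bigl(|Y|(|Y|+|DY|)\bigr)\qquad\text{in }H^2 .
\end{equation}
The Hessian in \(W\) is invertible, so \(\|P\|_{H^4}\le C|Y|\). As \(W_0\) is
critical in \(W\), the difference \(F_g(U)-F_g(h)-E\) is quadratic in \(P\).
Its differential is therefore \(O(|Y|(|Y|+\|DP\|))\).

Let \(\mathsf g\) be the pullback of the \(L^2\) metric by \(U\). Pairing
\eqref{eq:onM} with \(dU\) gives
\[
 Y=-\tfrac14\mathsf g^{-1}dE+O\bigl(|Y|(|Y|+|DY|+\|DP\|)\bigr).
\]
Near the origin the error can be absorbed, so \(|Y|\le C|dE|\le C|\xi|^3\).
Hence \(Y\) and \(P\) vanish on \(\{\xi=0\}\) together with their first
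derivatives. It follows that \(U(b,0)=h_b\) and that
\(|DY|+\|DP\|\le C|\xi|\).

At \(\xi=0\), the \(b\)-direction and the \(\xi\)-direction are complex lines of
different frequencies. They are therefore orthogonal, and \(\mathsf g\) is
conformal on each. This proves \eqref{eq:Y}.
\end{proof}

\section{Proof of the Geometric Theorem}\label{sec:main-proof}

\subsection{The valley}

For \(x_1>0\), put
\[
 \mathsf e=e^{-1/x_1},\qquad \mathsf n=x_2-\sin\log x_1 .
\]
Choose \(\gamma_0\in C_c^\infty(D_4)\) such that, on the rectangle
\([-1,1]\times[-2,2]\),
\[
 \gamma_0(x_1+ix_2)=
 \begin{cases}
  \mathsf e\,(\mathsf n^2+\mathsf e),&x_1>0,\\
  0,&x_1\le0 .
 \end{cases}
\]
For \(x_1>0\) we have
\[
 \nabla\gamma_0=\mathsf e\bigl(2\mathsf n\nabla\mathsf n
 +x_1^{-2}(\mathsf n^2+2\mathsf e)(1,0)\bigr),
 \qquad 1\le|\nabla\mathsf n|\le2/x_1 .
\]
Consider the strip \(T=\{0<x_1<2x_*,\ |\mathsf n|\le\mathsf e^{1/4}\}\), where
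\(x_*\) is small. On \(T\),
\begin{equation}\label{eq:valley}
 |\nabla\gamma_0|\ge\frac{\gamma_0}{2x_1},\qquad
 |\nabla\gamma_0|^2\le Cx_1^{-4}\,\mathsf e\,\gamma_0 .
\end{equation}
The first bound comes from the component of \(\nabla\gamma_0\) orthogonal to
\(\nabla\mathsf n\). On the sides \(|\mathsf n|=\mathsf e^{1/4}\),
\begin{equation}\label{eq:sides}
 \nabla\gamma_0=2\mathsf e\,\mathsf n\bigl(\nabla\mathsf n+O(x_1^{-2}|\mathsf n|)\bigr),
 \qquad \gamma_0=O(\mathsf e\,\mathsf n^2).
\end{equation}

The neighbourhood in Proposition~\ref{prop:reduced} depends on the metric.
We therefore place copies of the valley at all small scales, by setting
\[
 \gamma(\beta)=\sum_{j\ge1}2^{-j^2}\gamma_0\bigl(16(2^j\beta-1)\bigr).
\]
The summands have disjoint supports in \(D_1\). The sum is smooth, and
\(\gamma(0)=0\).

\subsection{The oscillating solution}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
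Let \(g\) be the metric that Theorem~\ref{thm:prescribe} gives for this
\(\gamma\) and some fixed small \(\delta\). Take \(j\) so large that the
\(j\)-th copy of the valley lies in a neighbourhood of \(b=0\) where
Proposition~\ref{prop:reduced} applies and \(c_6\le\frac12c_6(0)<0\). On this
copy use the coordinates
\[
 x_1+ix_2=16(2^jb/\delta-1),
\]
in which \(c_4=2^{-j^2}\gamma_0\). Choose \(M>1\) so that
\(2+3Mc_6\le-1\) and \(2+3c_6/M\ge1\) on the neighbourhood. With
\(p=|\xi|^2\), set
\[
 \Omega=\{(b,\xi):(x_1,x_2)\in T,\ c_4/M\le p\le Mc_4\}.
\]
The constants below do not depend on \(x_*\), which we take sufficiently
small.

On \(\Omega\), the expansion \eqref{eq:E} and the bounds \eqref{eq:valley} give
\(|dE|\le Cp^{5/2}\). Equation \eqref{eq:Y} then yields the precise form of
\eqref{eq:balance}:
\begin{align}
 (x_1,x_2)'&=-a_3\,p^2\bigl(\nabla\gamma_0+O(\gamma_0)\bigr),\label{eq:bdot}\\
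 p'&=-4a_2\,p^2\bigl(2c_4+3c_6p+O(p^{3/2})\bigr).\label{eq:pdot}
\end{align}
Here \(a_3\) is a positive constant multiple of \(a_1\). We draw three
conclusions for trajectories in \(\Omega\).

First, \eqref{eq:valley} and \eqref{eq:bdot} give
\begin{equation}\label{eq:decrease}
 -2a_3p^2|\nabla\gamma_0|^2\le\gamma_0'\le-\tfrac12a_3p^2|\nabla\gamma_0|^2<0 .
\end{equation}
In particular \(|c_4'|=o(p^2c_4)\), uniformly as \(x_*\to0\).

Second, trajectories cannot leave through the sides of \(T\). By
\eqref{eq:sides} and \eqref{eq:bdot}, the velocity there is a positive
multiple of \(-\mathsf n(\nabla\mathsf n+O(x_1^{-2}|\mathsf n|))\). The gradient
of \(|\mathsf n|-\mathsf e^{1/4}\) is
\(\operatorname{sgn}(\mathsf n)\nabla\mathsf n+O(x_1^{-2}|\mathsf n|)\). Their
inner product is negative.

Third, \eqref{eq:pdot} gives \(p'\ge2a_2p^2c_4\) on the face \(p=Mc_4\), and
\(p'\le-2a_2p^2c_4\) on the face \(p=c_4/M\). Since \(|c_4'|=o(p^2c_4)\),
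trajectories leave \(\Omega\) transversally through both faces.

We now apply Wa\.zewski's shooting argument \cite{Wazewski}. Start at
\((x_1,x_2)=(x_*,\sin\log x_*)\), with \(\xi>0\) and \(p\in[c_4/M,Mc_4]\).
Initially \(\gamma_0=e^{-2/x_*}\), and \(\gamma_0\ge e^{-2/x_1}\) throughout
\(T\). So \eqref{eq:decrease} keeps \(x_1\le x_*\). Nor can \(x_1\) reach \(0\) in
finite time, because \(p\) would then vanish and \(\{\xi=0\}\) consists of zeros
of \(Y\). A trajectory can thus leave \(\Omega\) only through one of the two
faces. The initial values of \(p\) that exit through the upper face and those
that exit through the lower face form disjoint, relatively open, nonempty
subsets of an interval. Hence some trajectory stays in \(\Omega\) for all
\(\tau\ge0\).

Along this trajectory \(\gamma_0\to0\). Otherwise \(\gamma_0\), and with it \(p\)
and \(|\nabla\gamma_0|\), would be bounded below, contradicting
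\eqref{eq:decrease}. It follows that \(p\to0\), \(x_1\to0\), and
\(x_2-\sin\log x_1\to0\). Since \(x_1\) is continuous in \(\tau\), the limit set
of \((x_1,x_2)\) is \(\{0\}\times[-1,1]\). Let \(I\) be the corresponding segment
in the \(b\)-plane.

Define
\[
 u(e^{-\tau}X)=U(b(\tau),\xi(\tau))(X),\qquad X\in S^3 .
\]
This is a classical harmonic map on the punctured ball, with
\(|du|\le C/r\). It is smooth there by elliptic regularity. The gradient bound
gives \(u\in W^{1,2}(B^4)\). Cutting off a test variation in \(B_\varepsilon\)
produces an error \(O(\varepsilon^2)\) in the weak equation and
\(O(\varepsilon)\) in the stationarity identity. Hence \(u\) is a stationary
harmonic map on \(B^4\).

Finally, \(\xi\to0\) and \(Y\to0\) along the trajectory. If
\(b(\tau_i)\to b_\infty\) with \(\tau_i\to\infty\), then the rescalings
\(u(e^{-\tau_i}\,\cdot)\) converge to the homogeneous extension of
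\(h_{b_\infty}\). By elliptic estimates, the convergence is smooth away from
the origin. The links of the tangent maps are therefore exactly the maps
\(h_b\) with \(b\in I\).
\end{proof}

\end{document}
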